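\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}

\title{Chern classes of stable rank 2 bundles on $\P^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to scaling, the Chern classes of the stable rank 2 vector bundles on the complex projective space $\P^4$: whenever $c_1^2<4c_2$, there is such a bundle with Chern classes $(kc_1,k^2c_2)$ for some $k\geq 1$. We also construct, for every $n\geq 4$, a stable bundle with $c_1=-1$ and $c_2=n(n-3)$.
\end{abstract}

\section{Introduction}

Let $E$ be a rank 2 vector bundle on the complex projective space $\P^4$. We view its Chern classes $c_1,c_2$ as integers, and put $\Delta(E):=c_1^2-4c_2$; this number is negative if $E$ is stable \cite{Ba}. Pulling back by an endomorphism of $\P^4$ given by forms of degree $k$ changes $(c_1,c_2)$ into $(kc_1,k^2c_2)$. Call a pair of integers $(c_1,c_2)$ \emph{realizable up to scaling} if, for some $k\geq 1$, there is a stable rank 2 bundle on $\P^4$ with Chern classes $(kc_1,k^2c_2)$. Which pairs have this property? This is the rational form of the old problem of finding the Chern classes of stable rank 2 bundles on $\P^4$ (see \cite{H}). The published examples in characteristic zero are derived from the Horrocks--Mumford bundle \cite{HM}, so for them $-\Delta/15$ is a square; the rank 2 constructions of \cite{MK} and \cite{KPR} require positive characteristic.

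We show that every pair with $c_1^2<4c_2$ is realizable up to scaling (Proposition \ref{main}). For the pairs $(-1,n(n-3))$, $n\geq 4$, one can take $k=1$ (Proposition \ref{series}); in general we do not determine the smallest possible $k$. Our bundles are obtained from a split one by two successive modifications along a union of $n$ hypersurfaces. To reach all pairs we let these hypersurfaces be multiple, with degrees and multiplicities read off from a rational point on a conic.

\section{Framed bundles}

All varieties are over $\C$. A vector bundle on the complement of a closed subset of codimension $\geq 2$ in a smooth variety has a unique reflexive extension. We say that the bundle \emph{extends at a point} if this extension is locally free there.

Let $X$ be a smooth variety, $P$ a nonzero regular function on $X$, and $M$ a rank 2 bundle on $X$. A \emph{framing} of $M$ along $P$ is a collection of local bases $(v,w)$ of $M$ covering $X$, whose transition matrices are scalar modulo $P$. These bases will be called \emph{adapted}.

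Let $g=(g_{ij})$ be a $2\times 2$ matrix of regular functions whose determinant is $P$, up to a unit. We let $M_g\subset M$ be the subsheaf with local basis
\[(v,w)\,g=(g_{11}v+g_{21}w\,,\ g_{12}v+g_{22}w)\,,\]
where $(v,w)$ is adapted. This does not depend on $(v,w)$: if $T=aI+PB$ is a transition matrix, then $g^{-1}Tg=aI+(Pg^{-1})Bg$ is regular, with invertible determinant. So $M_g$ is a rank 2 vector bundle, and it contains $PM$. Its formation commutes with pull-back by any morphism $X'\rightarrow X$ of smooth varieties such that $P$ remains nonzero on $X'$.

Near a point where $g\neq 0$, column operations (which do not change $M_g$) bring $g$ to one of the forms
\begin{equation}\label{elem}
\begin{pmatrix}1&0\\ t&P\end{pmatrix}\qquad\mbox{or}\qquad \begin{pmatrix}t'&P\\ 1&0\end{pmatrix}\,.
\end{equation}
There $M_g$ is an elementary transformation of $M$ in the sense of Maruyama \cite{M}. Taking for $t=1/t'$ the coordinate of $\P^1$, we get a rank 2 bundle $F(M)$ on $X\times\P^1$. Its restriction to $X\times\{t\}$ is generated by $PM$ and $v+tw$ for $t\neq\infty$, and by $PM$ and $w$ for $t=\infty$.

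To extend our bundles we will use a standard argument, which goes back to Grothendieck and Horrocks:

\begin{lem}\label{ext}
Let $X$ and $T$ be smooth varieties, $Z\subset X$ a closed subset of codimension $\geq 3$, and $F$ a vector bundle on $(X\smallsetminus Z)\times T$. Let $z\in Z$ and $t\in T$. If the restriction of $F$ to $(X\smallsetminus Z)\times\{t\}$ extends at $z$, then $F$ extends at $(z,t)$.
\end{lem}

\begin{proof}
We argue by induction on $\dim T$, the case of a point being trivial. Let $A$ be the local ring of $X\times T$ at $(z,t)$, and $U\subset\operatorname{Spec}A$ the complement of $Z\times T$. Let $f$ be a local coordinate on $T$ centered at $t$, and $U'\subset U$ the divisor $f=0$. By the induction hypothesis $F_{|U'}$ is trivial. Since the complement of $U'$ in $\operatorname{Spec}(A/f)$ has codimension $\geq 3$, this gives $H^1(U',F_{|U'})=0$. Hence multiplication by $f$ is surjective on $H^1(U,F)$.

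As $F$ is locally free and $Z$ has codimension $\geq 3$, the $A$-module $H^1(U,F)$ is finitely generated \cite[VIII, 2.3]{SGA}. It is therefore zero by Nakayama's lemma, so a basis of $F_{|U'}$ lifts to sections of $F$ on $U$. Since $\det F$ is trivial on $U$, their determinant is an element of $H^0(U,\O)=A$. It is a unit modulo $f$, hence a unit, and $F_{|U}$ is trivial.
\end{proof}

\section{A framing along the coordinate hyperplanes}

Fix distinct complex numbers $\lambda_1,\ldots,\lambda_n$. Let $V_n$ be the affine space with coordinates $x_1,\ldots,x_n$, $s_0,s_1,s_2$. In the end we will take $s_0=s_1=s_2=0$; these parameters serve to compare different values of $n$. We put $P:=x_1\cdots x_n$, $P_i:=P/x_i$, and
\[\sigma_i:=s_0+\sum_{j\neq i}\frac{1}{x_j}\ ,\qquad
h_i:=\lambda_i\sigma_i-s_1-\sum_{j\neq i}\frac{\lambda_j}{x_j}\ ,\qquad
\eta_i:=\lambda_i\sigma_i^2-s_2-\sum_{j\neq i}\frac{\lambda_j}{x_j^2}\ .\]
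On the open subset $P_i\neq 0$, the vectors
\[v_i:=(h_i+x_i\eta_i\,,\ 1)\ ,\qquad w_i:=(x_i/P_i\,,\ 0)\]
form a basis of the subsheaf of $\O^2$ consisting of the pairs $(a,b)$ with $a\equiv h_ib \pmod{x_i}$. On the intersection of two of these open subsets $P$ is invertible. So our subsheaves glue to a rank 2 bundle $M\subset\O^2$, framed along $P$ by the bases $(v_i,w_i)$, and defined where at most one $x_i$ vanishes.

Let $r<n$, and $\pi:=x_{r+1}\cdots x_n$. On the open subset $\pi\neq 0$ of $V_n$, consider the map $f$ to $V_r$ which keeps $x_1,\ldots,x_r$ and replaces $(s_0,s_1,s_2)$ by
\[\Bigl(s_0+\sum_{j>r}\frac{1}{x_j}\,,\ s_1+\sum_{j>r}\frac{\lambda_j}{x_j}\,,\ s_2+\sum_{j>r}\frac{\lambda_j}{x_j^2}\Bigr)\,.\]
We have
\begin{equation}\label{red}
f^*v_i=v_i\ ,\qquad f^*w_i=\pi w_i\qquad\mbox{for } i\leq r\,.
\end{equation}
Thus near a point where exactly $r$ of the $x_i$ vanish, $M$ is pulled back from $V_r$ (after renumbering). So are its adapted bases, except that the second vector is divided by the unit $\pi$.

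\begin{lem}\label{two}
The bundle $M$ and its framing extend to the open subset $U_n\subset V_n$ where at most two of the $x_i$ vanish.
\end{lem}

\begin{proof}
By (\ref{red}) we may assume $n=2$. Write $x=x_1$, $y=x_2$, $d=\lambda_1-\lambda_2$. The functions
\[\rho_1:=yh_1=d+(\lambda_1s_0-s_1)y\ ,\qquad \rho_2:=xh_2=-d+(\lambda_2s_0-s_1)x\]
are units near $x=y=0$. So is $\alpha:=\rho_1^2+\rho_2^2-d^2$, and $\alpha\equiv\rho_i^2\pmod{x_i}$. We work on the open subset $\rho_1\rho_2\alpha\neq 0$.

Put $\varphi_i:=1/h_i-x_i\eta_i/h_i^2$. Since $y^2\eta_1=d+2\lambda_1s_0y+(\lambda_1s_0^2-s_2)y^2$, the function
\[\varphi_1=\frac{y}{\rho_1}-x\,\frac{y^2\eta_1}{\rho_1^2}\]
is regular, and is congruent modulo $y^2$ to
\[\varphi_0:=\frac{y-x}{d}-\frac{2s_1xy}{d^2}\ .\]
Now $\varphi_0$ does not change when we exchange the indices $1$ and $2$, so $\varphi_2\equiv\varphi_0\pmod{x^2}$. Therefore the regular function $\varphi:=\varphi_1+\varphi_2-\varphi_0$ satisfies $\varphi\equiv\varphi_i\pmod{x_i^2}$ for $i=1,2$.

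We claim that
\[v:=(1,\varphi)\ ,\qquad w:=(0,-P/\alpha)\]
is the required basis. It is a basis of $\O^2$ where $P\neq 0$. Near a point where $x_i=0$ and $P_i\neq 0$, the function $\tilde h:=h_i+x_i\eta_i$ is a unit, and we have modulo $x_i^2\O^2$
\[\tilde h\,v\equiv v_i\ ,\qquad \tilde h\,w\equiv \Bigl(0,-\frac{x_i}{P_i\tilde h}\Bigr)=w_i-\frac{x_i}{P_i\tilde h}\,v_i\ .\]
As $x_i^2\O^2\subset x_iM$, the pair $\tilde h\,(v,w)$ is congruent to $(v_i,w_i)$ modulo $x_iM=PM$. This proves the claim.
\end{proof}

When $s_0=s_1=s_2=0$, the sections $(a,b)$ of $M$ satisfy
\begin{equation}\label{cong}
P_i\,a\equiv\rho_i\,b\pmod{x_i}\quad\mbox{for all }i\,,\qquad\mbox{where }\ \rho_i:=P_ih_i=\sum_{j\neq i}(\lambda_i-\lambda_j)\frac{P}{x_ix_j}\ .
\end{equation}
In low degree these congruences have only the obvious solutions, even after substituting forms for the $x_i$:

\begin{lem}\label{low}
Let $n\geq 3$ and $r:=\min(n,4)$. Let $x_1,\ldots,x_n$ be forms of degree $e>0$ in a polynomial ring $R$, any $r$ of which form a regular sequence. Let $a,b\in R$ be forms of degrees $d-e$ and $d$ satisfying \emph{(\ref{cong})}. If $d<(n+r-3)e$, then $P$ divides $a$ and $b$.
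\end{lem}

\begin{proof}
At a common zero of $x_i$, $P_i$ and $\rho_i$, three of the $x_j$ vanish. Hence these three forms are a regular sequence, and (\ref{cong}) gives
\[(a,b)\equiv\beta_i\,(\rho_i,P_i)\pmod{x_i}\]
for some form $\beta_i$ of degree $d-(n-1)e<(r-2)e$. Modulo $(x_i,x_j)$ we have $\rho_i\equiv-\rho_j\equiv(\lambda_i-\lambda_j)P/(x_ix_j)$, which is not a zero divisor; thus $\beta_i\equiv-\beta_j$. Applying this to the three pairs of a triple $i,j,k$, we find $\beta_i\in(x_i,x_j,x_k)$.

If $n=3$ this forces $\beta_i=0$, since $\deg\beta_i<e$. If $n\geq 4$, take a fourth index $l$. As $R$ is flat over $\C[x_i,x_j,x_k,x_l]$, we have
\[\beta_i\in(x_i,x_j,x_k)\cap(x_i,x_j,x_l)\cap(x_i,x_k,x_l)=(x_i\,,\ x_jx_k\,,\ x_jx_l\,,\ x_kx_l)\,,\]
so $x_i$ divides $\beta_i$, since $\deg\beta_i<2e$. In both cases $a$ and $b$ are divisible by each $x_i$, hence by $P$.
\end{proof}

From now on $F$ denotes the bundle $F(M)$ on $U_n\times\P^1$.

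\begin{prop}\label{three}
Let $(z,t)\in V_n\times\P^1$. The bundle $F$ extends at $(z,t)$ in each of the following cases:
\begin{itemize}
\item[\rm (i)] $t=\infty\,;$
\item[\rm (ii)] at most three of the $x_i$ vanish at $z$.
\end{itemize}
In particular, for any $z$, the bundle $F$ extends at $(z,t)$ for all but finitely many $t$.
\end{prop}

\begin{proof}
(i) The vectors $Pv_i$ and $w_i$ generate $P\,\O^2$ where $P_i\neq 0$. So the restriction of $F$ to $U_n\times\{\infty\}$ is the trivial bundle $P\,\O^2$, and Lemma \ref{ext} applies. The last assertion follows, because the set of points where $F$ does not extend is closed.

\smallskip
(ii) By (\ref{red}) we may assume $n=3$; the unit $\pi$ only rescales $t$. We give $x_i,s_0,s_1,s_2,t$ the degrees $1,-1,-1,-2,0$, and the two basis vectors of $\O^2$ the degrees $1$ and $0$. Then $v_i$ and $w_i$ are homogeneous of degree $0$, so $F$ is equivariant for the corresponding action of $\C^*$.

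First set $s_0=s_1=s_2=0$. Then $F$ defines a family $(F_t)_{t\in\P^1}$ of vector bundles on $\P^2$, contained in $\O(-1)\oplus\O$. They all have the Chern classes of $F_\infty=\O(-4)\oplus\O(-3)$, and $H^0(F_t(2))=0$ by Lemma \ref{low}. The space $H^2(F_t(3))$ is dual to $H^0(F_t(1))=0$, and $\chi(F_t(3))=1$; so $F_t(3)$ has a nonzero section. This section does not vanish along a curve, and $c_2(F_t(3))=0$, so it vanishes nowhere. Thus $F_t$ is an extension of two line bundles, hence splits, and its pull-back to $\C^3\smallsetminus\{0\}$ is trivial.

By Lemma \ref{ext}, with $X=\C^3$, $Z=\{0\}$ and $T=\C^3\times\P^1$, the bundle $F$ extends at every point where $s_0=s_1=s_2=0$. Now the set where $F$ does not extend is closed, stable under $\C^*$, and contained in $x_1=x_2=x_3=0$. The closure of any orbit in this last subvariety meets $s_0=s_1=s_2=0$. Hence that set is empty.
\end{proof}

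\section{Vector bundles on $\P^4$}

Let $n\geq 4$. We now take for $x_1,\ldots,x_n$ forms of degree $e>0$ on $\C^5$, any four of which form a regular sequence. They define a map $\psi:\C^5\smallsetminus\{0\}\rightarrow V_n$, with $s_0=s_1=s_2=0$. Let $g$ be a $2\times 2$ matrix of forms with
\begin{equation}\label{deg}
\det g=P\ ,\qquad \deg g_{1j}=d_j\ ,\qquad \deg g_{2j}=d_j+(n-3)e\ ,\qquad d_1+d_2=3e\,.
\end{equation}
At a point $\xi$ where $g(\xi)$ has rank one, we denote by $t(\xi)\in\P^1$ the ratio $g_{2j}(\xi)/g_{1j}(\xi)$ given by a nonzero column. We make the following assumptions:
\begin{itemize}
\item[(a)] $g(\xi)\neq 0$ at each point $\xi\neq 0$ where three of the $x_i$ vanish;
\item[(b)] each of the finitely many lines of $\C^5$ along which four of the $x_i$ vanish contains a point $\xi\neq 0$ such that $F$ extends at $(\psi(\xi),t(\xi))$;
\item[(c)] $g_{11}$ and $g_{12}$ have no common factor.
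\end{itemize}
By Proposition \ref{three}, once a point $\xi$ is chosen on each of these lines, (b) excludes only finitely many values of $t(\xi)$.

\begin{prop}\label{bundle}
Under these assumptions $(\psi^*M)_g$ defines a stable rank $2$ vector bundle $E$ on $\P^4$, with
\[c_1(E)=-(2n+1)e\qquad\mbox{and}\qquad\Delta(E)=(d_1-d_2)^2-4(n-1)(n-2)e^2\,.\]
\end{prop}

\begin{proof}
The bundle $(\psi^*M)_g$ is defined on $\psi^{-1}(U_n)$, whose complement has codimension 3. Give the two basis vectors of $\O^2$ the degrees $e$ and $0$. Then $v_i$ has degree $0$, $w_i$ has degree $(3-n)e$, and the two vectors $(v_i,w_i)\,g$ are homogeneous, of degrees $d_1$ and $d_2$. Thus $\psi^*M$, its framing and $(\psi^*M)_g$ are $\C^*$-equivariant, and the reflexive extension of $(\psi^*M)_g$ descends to a sheaf $E\subset\O(-e)\oplus\O$ on $\P^4$.

Let $\xi\neq 0$ be a point outside $\psi^{-1}(U_n)$. By (a) we can put $g$ in one of the forms (\ref{elem}) near $\xi$. This gives a map $\tau$ from a neighborhood of $\xi$ to $\P^1$, with $\tau(\xi)=t(\xi)$, such that $(\psi^*M)_g\cong(\psi,\tau)^*F$. By Proposition \ref{three} and (b), after replacing $\xi$ by a multiple if necessary, $F$ extends at $(\psi(\xi),t(\xi))$. Hence $(\psi^*M)_g$ extends at $\xi$, and $E$ is locally free.

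\smallskip
Each of the inclusions $(\psi^*M)_g\subset\psi^*M\subset\O^2$ has determinant $P$, so $c_1(E)=-(2n+1)e$. To compute $c_2$ we restrict to a general plane $\Pi$. It contains no point where three of the $x_i$ vanish, so $\psi^*M$ defines a vector bundle $N$ on $\Pi$. Let $C\subset\Pi$ be the curve $P=0$. We view $g$ as a homomorphism
\[G':=\O_\Pi(-d_1)\oplus\O_\Pi(-d_2)\longrightarrow G:=\O_\Pi\oplus\O_\Pi((n-3)e)\,,\]
and denote by $Q$ its cokernel. The framing is an isomorphism $N_{|C}\cong\theta\otimes G_{|C}$, for some line bundle $\theta$ on $C$, and it identifies $N/E_{|\Pi}$ with $\theta\otimes Q$. Since $\det g=P$, the sheaves $Q$ and $\O_C$ have the same length at each generic point of $C$, so $\chi(\theta\otimes Q)=\chi(Q)+\deg\theta$. Therefore
\[\chi(E_{|\Pi})-\chi(G')=\chi(N)-\chi(G)-\deg\theta\,.\]
This holds for every matrix $g$ satisfying (\ref{deg}), whether or not (a), (b) and (c) hold. The right-hand side does not depend on $g$, and neither do $c_1(E)$ and $c_1(G')$. By Riemann--Roch, $c_2(E)-d_1d_2$ does not depend on $g$. For the diagonal matrix with entries $P$ and $1$, we have $E=\O(-(n+1)e)\oplus\O(-ne)$ and $d_1d_2=n(3-n)e^2$. Hence in general
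\[c_2(E)=2n(n-1)e^2+d_1d_2\,.\]
Since $4d_1d_2=9e^2-(d_1-d_2)^2$, this gives the formula for $\Delta(E)$.

\smallskip
To prove that $E$ is stable we must show that $H^0(E(d))=0$ for $d\leq(n+\frac12)e$. A section of $E(d)$ is a pair $(a,b)$ of forms of degrees $d-e$ and $d$, which satisfies (\ref{cong}). By Lemma \ref{low} both are divisible by $P$. Thus $a=0$ and $b=Pb'$, with $\deg b'\leq e/2$. At a generic point of $x_i=0$ we have
\[(0,P)=Pv_i-(h_i+x_i\eta_i)P_i^2\,w_i\,,\]
and the coefficient of $w_i$ is a unit. Since $Pv_i$ belongs to $(\psi^*M)_g$, so does $b'w_i$. This means that $b'g_{11}/P$ and $b'g_{12}/P$ are regular at that point. By (c) it follows that $x_i$ divides $b'$, hence $b'=0$.
\end{proof}

\section{Examples of stable bundles}

The simplest choice of $g$ already gives an infinite series:

\begin{prop}\label{series}
For every $n\geq 4$ there is a stable rank $2$ vector bundle on $\P^4$ with $c_1=-1$ and $c_2=n(n-3)$.
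\end{prop}

\begin{proof}
Take for $x_1,\ldots,x_n$ general linear forms, and $g=\begin{pmatrix}1&0\\ f&P\end{pmatrix}$, with $f$ a general form of degree $n-3$. Then (\ref{deg}) holds with $e=1$, $d_1=0$, $d_2=3$. Conditions (a) and (c) are clear, and (b) holds because $t(\xi)=f(\xi)$ and $f$ is general. The bundle $E$ of Proposition \ref{bundle} has
\[\Delta(E)=9-4(n-1)(n-2)=1-4n(n-3)\,,\]
so $E(n)$ has the required Chern classes.
\end{proof}

\begin{rem}
For $n=4$ we find the Chern classes $(-1,4)$ of the Horrocks--Mumford bundle. That bundle is known to be obtained from a split one by a modification along five hyperplanes; see \cite{AHW}, and \cite{SEK} for related reflexive sheaves. The next values of $\Delta$ are $-39$, $-71$, $-111$; none of them is $-15$ times a square.
\end{rem}

To move $d_1-d_2$ we need matrices $g$ which vanish somewhere, but not where three of the $x_i$ do. We will find them by taking the $x_i$ to be high powers. The use of multiple hypersurfaces to construct rank 2 bundles on $\P^4$ appears in the work of Mohan Kumar \cite{MK}, in positive characteristic. For $m=2$, the matrix below is closely related to Str\o mme's specializations of the trivial bundle on $\P^2$ \cite{S}.

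\begin{prop}\label{main}
Let $c_1$ and $c_2$ be integers. There exist an integer $k\geq 1$ and a stable rank $2$ vector bundle on $\P^4$ with Chern classes $(kc_1,k^2c_2)$ if and only if $c_1^2<4c_2$.
\end{prop}

\begin{proof}
The inequality is necessary by \cite{Ba}. Assume that it holds, and put
\[\delta:=4c_2-c_1^2\geq 3\ ,\qquad n:=\delta+2\,.\]
The ellipse
\begin{equation}\label{conic}
y^2+\delta z^2=4(n-1)(n-2)=4\delta(\delta+1)
\end{equation}
contains the rational point $(2\delta,2)$, so its rational points are dense in its real points. We choose one with $|y|<3$ and $z>0$, and write
\[\frac{y+3}{2n}=\frac{\ell}{m}\]
with positive integers $\ell,m$. We have $n\ell<3m$, and in particular $\ell<m$. Finally we choose a positive integer $\nu$ such that $e:=m^2\nu$ and $k:=ez$ are even integers.

Let $u_1,\ldots,u_n,p,q$ be forms on $\C^5$ with
\[\deg u_i=m\nu\ ,\qquad \deg p=\bigl((n-3)m+n\ell\bigr)\nu\ ,\qquad \deg q=(3m-n\ell)\nu\,.\]
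These degrees are positive, so we may assume that no five of the forms have a common zero in $\P^4$. We put $x_i:=u_i^m$ and $u:=u_1\cdots u_n$; then the $x_i$ have degree $e$, any four of them form a regular sequence, and $P=u^m$.

The forms $pq$ and $u$ have the same degree $nm\nu$. We split the product
\[(pq)^m+u^m=\prod_{\zeta^m=-1}(pq-\zeta u)\]
as $f_1f_2$, where $f_1$ is the product of $\ell$ of the factors and $f_2$ the product of the others, and we put
\[g:=\begin{pmatrix}f_1&q^m\\ p^m&f_2\end{pmatrix}\,.\]
Then $\det g=u^m=P$, and (\ref{deg}) holds with
\[d_1=n\ell m\nu\ ,\qquad d_2=(3m-n\ell)m\nu\ ,\qquad\mbox{so that}\quad d_1-d_2=ye\,.\]

Let us check our assumptions. Where three of the $u_i$ vanish, $p$ and $q$ do not both vanish; this gives (a). Modulo $q$ the form $f_1$ is a nonzero scalar multiple of $u^\ell$, which is prime to $q$; this gives (c). At a point $\xi\neq 0$ where four of the $u_i$ vanish, $p$ and $q$ are both nonzero, and
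\[t(\xi)=p(\xi)^{m-\ell}/q(\xi)^{\ell}\,.\]
As $\ell<m$, condition (b) holds after multiplying $p$ by a general scalar.

Proposition \ref{bundle} now provides a stable rank 2 bundle $E$ on $\P^4$, and by (\ref{conic})
\[\Delta(E)=e^2\bigl(y^2-4(n-1)(n-2)\bigr)=-\delta e^2z^2=k^2(c_1^2-4c_2)\,.\]
Since $c_1(E)$ and $kc_1$ are even, some twist of $E$ has first Chern class $kc_1$. Its second Chern class is then $k^2c_2$.
\end{proof}

\begin{rem}
Some scaling is unavoidable in Proposition \ref{main}. By Riemann--Roch, a rank 2 bundle on $\P^4$ satisfies Schwarzenberger's congruence: $12$ divides $c_2(c_2+1)$ if $c_1=0$, and $c_2(c_2+2)$ if $c_1=-1$ (in Proposition \ref{series} the latter number is $n(n-1)(n-2)(n-3)$). Even this condition does not suffice, since there is no stable bundle with Chern classes $(0,3)$ \cite{BE}. We do not know for which pairs one can take $k=1$.
\end{rem}

\end{document}
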